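\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb N}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}\newcommand{\E}{\mathbb E}\newcommand{\Pp}{\mathbb P}
\newcommand{\cO}{\mathcal O}\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cU}{\mathcal U}\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\Rel}{Rel}

\begin{document}
\title{A spectral criterion for joint ergodicity of commuting transformations along arbitrary equidistributed sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
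Let $a:\N\to\Z$ be any sequence along which the mean ergodic theorem holds. We prove that commuting measure preserving transformations $T_1,\dots,T_k$ satisfy
\[
\lim_{N\to\infty}\frac1N\sum_{n=1}^N\prod_{j=1}^kT_j^{a(n)}f_j=\prod_{j=1}^k\int f_j\,d\mu
\]
in $L^2$ for all bounded $f_1,\dots,f_k$ if and only if $T_1\times\dots\times T_k$ and all $T_iT_j^{-1}$, $i\ne j$, are ergodic. For $a(n)=n$ this is the theorem of Berend and Bergelson. No smoothness, growth or additive structure is required of $a$.

We also show that Weyl's criterion characterizes the families of sequences that are jointly ergodic for commuting ergodic transformations. The main technical result is a multiple mixing theorem for weakly mixing extensions of $\Z^d$-systems, proved without van der Corput's inequality.
\end{abstract}

\section{Introduction}

Let $T$ be an invertible measure preserving transformation of a standard probability space $(X,\cB,\mu)$. Write $Tf=f\circ T$, $\T=\R/\Z$ and $e(x)=e^{2\pi ix}$. By the spectral theorem, the averages $\frac1N\sum_{n\le N}T^{a(n)}f$ converge to $\int f\,d\mu$ in $L^2$, for every ergodic $T$ and every $f$, exactly when
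\begin{equation}\label{weyl}
\lim_{N\to\infty}\frac1N\sum_{n=1}^Ne(\theta a(n))=0\qquad\text{for all }\theta\in\T\setminus\{0\}.
\end{equation}
We will need this condition in the following generality.

\begin{Definition}
A sequence $(\nu_N)$ of probability measures on $\Z^r$ is \emph{ergodic} if $\int e(\theta\cdot a)\,d\nu_N(a)\to0$ for every nonzero $\theta\in\T^r$. A sequence $a:\N\to\Z^r$ is \emph{ergodic} (or Hartman uniformly distributed) if the measures $\frac1N\sum_{n\le N}\delta_{a(n)}$ are.
\end{Definition}

In this paper we show that \eqref{weyl} also governs the multiple averages
\begin{equation}\label{mult}
\frac1N\sum_{n=1}^NT_1^{a(n)}f_1\cdots T_k^{a(n)}f_k
\end{equation}
of commuting transformations. No spectral theorem is available for \eqref{mult}, yet the known answers are often spectral. Berend and Bergelson \cite{BB} proved that, for $a(n)=n$, these averages converge to the product of the integrals for all bounded functions if and only if
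\begin{equation}\label{BB}
T_1\times\dots\times T_k\text{ is ergodic, and }T_iT_j^{-1}\text{ is ergodic for all }i\ne j.
\end{equation}
For $T_j=T^j$, Moreira and Richter \cite{MR} refined the decomposition of Bergelson, Host and Kra \cite{BHK}. They deduced that the limit is unchanged along arithmetic progressions, Beatty sequences, squarefree numbers and primes when $T$ avoids certain eigenvalues, and they asked about commuting transformations.

Criteria of the type \eqref{BB} have since been proved for generalized linear, polynomial and Hardy field iterates \cite{BLS,DKS,FKu,DKKST}; see the survey \cite{Kuca}. These results exploit the fact that repeated differencing simplifies the sequence, through van der Corput's inequality. The closest general results are those of Frantzikinakis \cite{Fr23} for one transformation and of Frantzikinakis and Kuca \cite{FKu} for commuting ones. They derive joint ergodicity from equidistribution together with the \emph{hypothesis} that the averages are controlled by Host--Kra seminorms. Differencing does not verify that hypothesis for sequences such as $\lfloor n^{\log n}\rfloor$ (cf.\ \cite[Section 2]{Fr16}).

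We prove that \eqref{BB} is necessary and sufficient along \emph{every} ergodic sequence, and that the seminorm hypothesis can be removed from the criterion for joint ergodicity.

For commuting transformations there is a concrete obstacle. Ledrappier's system \cite{Led} consists of the arrays $x\in(\Z/2\Z)^{\Z^2}$ with $x_m+x_{m+e_1}+x_{m+e_2}=0$, together with the two shifts $T_1,T_2$. It is mixing, so $T_1\times T_2$ and $T_1T_2^{-1}$ obey the mean ergodic theorem along $2^n$. Nevertheless $f=(-1)^{x_0}$ satisfies $T_1^{2^n}f\cdot T_2^{2^n}f=f$. Thus \eqref{weyl} has to be used in systems other than the given one.

Our proof does this as follows. A failure of the theorem produces a joining in which every proper set of coordinates is independent. In a suitable extension, this joining contains an exact linear relation among characters of compact groups. We transfer the relation to a finitely generated commutative ring, and apply \eqref{weyl} to a solenoid built from the finite quotients of that ring.

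Several ingredients come from earlier work. Sated extensions are due to Austin \cite{Au}, and pairwise independent joinings were brought into focus by del Junco and Rudolph \cite{dJR}. Lemma \ref{toyoda} is a measurable relative of Toyoda's theorem on medial quasigroups \cite{To}. The use of associated primes follows Kitchens and Schmidt \cite{KS}, and Lemma \ref{unique} is a form of Furstenberg's unique ergodicity argument for group extensions. The preprint \cite{OAI} treats the related problem of Rokhlin on multiple mixing of one transformation; we do not use it.

\paragraph{Structure of the paper:}
Section \ref{results} states the results and Section \ref{prelim} collects background. The main technical result, Theorem \ref{main}, is reduced in Section \ref{reduction} to a statement about bundles of countable abelian groups, which is proved in Section \ref{bundles}. The multiple ergodic theorems are deduced from Theorem \ref{main} in Section \ref{applications}.

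\section{Statement of results}\label{results}

Let $\Gamma$ be a finitely generated free abelian group, acting by measure preserving transformations $T^g$. A \emph{pattern} is a tuple of homomorphisms $p_0,\dots,p_k:\Z^r\to\Gamma$. Its \emph{difference groups} are
\[
H_{ij}=(p_i-p_j)(\Z^r),\qquad i\ne j.
\]
Our main technical result needs no ergodicity assumption on the action. Weakly mixing extensions are recalled in Section \ref{prelim}.

\begin{Theorem}\label{main}
Let $(\nu_N)$ be an ergodic sequence of measures on $\Z^r$ and let $p_0,\dots,p_k$ be a pattern. Let $X\to Z$ be an extension of $\Gamma$-systems that is weakly mixing for every $H_{ij}$. Then for all $f_0,\dots,f_k\in L^\infty(X)$,
\[
\lim_{N\to\infty}\int\Big\|\E\Big(\prod_{j=0}^kT^{p_j(a)}f_j\,\Big|\,Z\Big)-\prod_{j=0}^kT^{p_j(a)}\E(f_j\mid Z)\Big\|_{L^1}\,d\nu_N(a)=0.
\]
\end{Theorem}

Our principal application is the following. For commuting $\Z^r$-actions, $T_iT_j^{-1}$ denotes the action $a\mapsto T_i^aT_j^{-a}$, and $T_1\times\dots\times T_k$ denotes the action $a\mapsto T_1^a\times\dots\times T_k^a$.

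\begin{Theorem}\label{thmBB}
Let $(\nu_N)$ be an ergodic sequence of measures on $\Z^r$, and let $T_1,\dots,T_k$ be commuting measure preserving $\Z^r$-actions on $X$. Then
\begin{equation}\label{JE}
\lim_{N\to\infty}\int\prod_{j=1}^kT_j^af_j\,d\nu_N(a)=\prod_{j=1}^k\int f_j\,d\mu\qquad\text{in }L^2(X)
\end{equation}
for all $f_1,\dots,f_k\in L^\infty(X)$ if and only if \eqref{BB} holds.
\end{Theorem}

For instance, Theorem \ref{thmBB} applies to the superpolynomial sequences $\lfloor\exp((\log n)^c)\rfloor$ with $1<c<3/2$, which are ergodic by Karatsuba's estimate \cite{Ka} (see also \cite{DMW}). It also applies to the sparse random sequences shown to be ergodic in \cite{Bo}.

Letting each transformation use its own coordinate of the parameter, we obtain a Weyl criterion for joint ergodicity.

\begin{Corollary}\label{corWeyl}
For $a_1,\dots,a_k:\N\to\Z$ the following are equivalent.
\begin{enumerate}
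\item[(i)] For all commuting ergodic transformations $T_1,\dots,T_k$ and all bounded $f_j$, the averages $\frac1N\sum_{n\le N}\prod_jT_j^{a_j(n)}f_j$ converge to $\prod_j\int f_j\,d\mu$ in $L^2$.
\item[(ii)] $\frac1N\sum_{n\le N}e(\theta_1a_1(n)+\dots+\theta_ka_k(n))\to0$ for all nonzero $(\theta_1,\dots,\theta_k)\in\T^k$.
\end{enumerate}
\end{Corollary}

When the product transformation is not ergodic, the limit of \eqref{mult} need not be constant, and we identify it by comparison with $a(n)=n$. Say that $a$ is \emph{equidistributed in $k$-step nilsystems} if the sequences $\psi(a(n))$ and $\psi(n)$ have the same Ces\`aro limit for every $k$-step nilsequence $\psi$. Commuting ergodic transformations have the same Host--Kra factors \cite{FKr}, which we denote by $\cZ_s$.

\begin{Theorem}\label{thmNil}
Let $a:\N\to\Z$ be an ergodic sequence. Let $T_1,\dots,T_k$ be commuting ergodic transformations with $T_iT_j^{-1}$ ergodic for $i\ne j$. If the identity
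\begin{equation}\label{same}
\lim_{N\to\infty}\frac1N\sum_{n=1}^N\prod_{j=1}^kT_j^{a(n)}f_j=\lim_{N\to\infty}\frac1N\sum_{n=1}^N\prod_{j=1}^kT_j^nf_j\qquad\text{in }L^2(X)
\end{equation}
holds for all bounded $\cZ_k$-measurable functions, then it holds for all bounded functions. In particular, it holds whenever $a$ is equidistributed in $k$-step nilsystems.
\end{Theorem}

Finally, Theorem \ref{thmBB} has a counterpart for flows. It covers, for example, dilated spheres in dimension $r\ge2$.

\begin{Corollary}\label{corFlow}
Let $\sigma$ be a probability measure on $\R^r$ whose Fourier transform vanishes at infinity. Let $T_1,\dots,T_k$ be commuting measurable measure preserving $\R^r$-actions satisfying \eqref{BB}. Then for all bounded $f_j$,
\[
\lim_{t\to\infty}\int\prod_{j=1}^kT_j^{ts}f_j\,d\sigma(s)=\prod_{j=1}^k\int f_j\,d\mu\qquad\text{in }L^2(X).
\]
\end{Corollary}

\begin{Remark}
If some $T_iT_j^{-1}$ is not ergodic, Theorem \ref{main} still supplies a characteristic factor (see Lemma \ref{tower}), but we do not evaluate the limit on that factor. We therefore do not obtain a multidimensional Szemer\'edi theorem along general sequences. For two transformations along polynomial and Hardy sequences, that case is treated in \cite{FKu2}.
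\end{Remark}

\section{Preliminaries}\label{prelim}

\subsection{Ergodic sequences}

Let $(\nu_N)$ be ergodic. By the spectral theorem, the mean ergodic theorem holds along $(\nu_N)$ for every unitary representation of $\Z^r$. By Weyl's criterion, for any homomorphism $\varphi$ from $\Z^r$ to a compact metrizable abelian group, $\varphi\nu_N$ converges to the Haar measure of $\overline{\varphi(\Z^r)}$. Taking $\varphi=\epsilon\ell\bmod1$ with small generic $\epsilon$ gives
\begin{equation}\label{slab}
\nu_N\{a:|\ell(a)|\le C\}\to0\qquad\text{for every nonzero linear form }\ell\text{ and every }C.
\end{equation}
The measures $\nu_N\times\nu_N$ form an ergodic sequence. So does any sequence whose $N$-th term is a convex combination of the $\nu_{N'}$ with $N'\ge N$.

\subsection{Compact and weakly mixing extensions}

Let $X\to Z$ be an extension of $\Gamma$-systems and let $H\le\Gamma$. The extension is \emph{weakly mixing for $H$} if every $H$-invariant function on $X\times_ZX$ is $Z$-measurable. Equivalently, whenever $f,g$ are bounded and $\E(g\mid Z)=0$, the F\o lner averages over $h\in H$ of $\|\E(f\,T^hg\mid Z)\|_{L^2}$ tend to zero. It is \emph{compact for $H$} if $L^2(X)$ is spanned by finitely generated $H$-invariant $L^\infty(Z)$-modules.

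We use the following facts from the Furstenberg--Zimmer theory \cite{Fu,Zi}; see \cite[Chapter 3]{KL} for non-ergodic actions. Every extension has a largest intermediate extension that is compact for $H$, and this is trivial exactly when the extension is weakly mixing for $H$. Inside any common extension, a compact and a weakly mixing extension of $Z$ are relatively independent.

\begin{Lemma}\label{tower}
Fix a pattern. Every extension $X\to Z$ admits a countable transfinite tower of $\Gamma$-invariant factors $Z=D_0\subset D_1\subset\dots\subset D$, continuous at limit ordinals, such that each step is compact for some $H_{ij}$ and $X\to D$ is weakly mixing for all $H_{ij}$.
\end{Lemma}

\begin{proof}
If $X\to D_\beta$ is not weakly mixing for $H_{ij}$, let $D_{\beta+1}$ be the largest intermediate extension compact for $H_{ij}$. It is $\Gamma$-invariant because $\Gamma$ is abelian. The process stops at a countable ordinal because $L^2(X)$ is separable.
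\end{proof}

\subsection{Random measures}

It is convenient to describe an extension by its fibre measures. A \emph{fibred system} $(X,\xi)$ consists of a compact metrizable $\Gamma$-space $X$ and a random probability measure $\xi$ on $X$ whose law is $\Gamma$-invariant. We call it \emph{weakly mixing} if the law of $(\xi,x)$, where $x$ is sampled from $\xi$, is a weakly mixing extension of the law of $\xi$ for every $H_{ij}$. The covariance form of the definition shows that weak mixing passes to inverse limits and to products of jointly stationary random measures.

An \emph{extension} of $(X,\xi)$ is a fibred system $(Y,\eta)$ with a continuous equivariant map $\pi:Y\to X$ such that $\pi\eta$ has the law of $\xi$. A \emph{refinement} of $\eta$ is a random measure $\eta'$ on $Y$, jointly stationary with $\eta$, such that $\E(\eta'\mid\eta)=\eta$.

\begin{Lemma}\label{refine}
Every fibred system $(Y,\eta)$ has a weakly mixing refinement $\eta'$ such that $\pi\eta'=\pi\eta$ for every continuous equivariant $\pi$ for which $\pi\eta$ is weakly mixing.
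\end{Lemma}

\begin{proof}
Apply Lemma \ref{tower} to the extension $(\eta,y)\mapsto\eta$, and let $\eta'$ be the conditional law of $y$ given $D$. Suppose that the conditional law of $\pi y$ given $D_\beta$ is $\pi\eta$. Then $\pi y$ generates a weakly mixing extension of $D_\beta$, so it is independent of $D_{\beta+1}$ over $D_\beta$. The claim follows by transfinite induction.
\end{proof}

We will repeatedly pass to limits of joint laws. If the law of a variable does not depend on $N$, then bounded measurable functions of it are approximable in $L^1$ by continuous ones, uniformly in $N$. We use such functions as test functions without further comment.

\subsection{Relations of a joining}

Let $k\ge2$. A probability measure $\lambda$ on a product of $k+1$ standard Borel spaces is \emph{$k$-independent} if any $k$ of its coordinates are independent. A \emph{relation} of $\lambda$ is a tuple $(\chi_0,\dots,\chi_k)$ of unimodular functions, each taken up to a scalar, such that $\prod_j\chi_j(x_j)$ is almost surely constant. The relations form a group $\Rel(\lambda)$.

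\begin{Lemma}\label{rigid}
If $\lambda$ is $k$-independent, then distinct relations have orthogonal entries in every position. In particular, $\Rel(\lambda)$ is countable and projects injectively to each coordinate.
\end{Lemma}

\begin{proof}
It suffices to show that a relation with $\int\chi_0\ne0$ is trivial. Write $\chi_0=c\prod_{l\ge1}\bar\chi_l$ and condition on $x_j$, where $j\ge1$. This gives $\int\chi_0=c\,\bar\chi_j\prod_{l\ne0,j}\int\bar\chi_l$. So each $\chi_j$ is constant, and hence so is $\chi_0$.
\end{proof}

\begin{Lemma}\label{split}
Let $(x_{ij})_{0\le i,j\le k}$ be a random array in which any $k$ rows are independent and any $k$ columns are independent. Suppose that each entry of a relation of some row is measurable with respect to the rest of its column. Then this relation extends to a matrix $(\chi_{ij})$ all of whose rows and columns are relations.
\end{Lemma}

\begin{proof}
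We may assume the row is row $0$. Write $\chi_{0j}(x_{0j})=F_j(x_{1j},\dots,x_{kj})$, so that $\prod_jF_j$ is constant. Fix $i\ge1$, and let $y_j$ consist of the entries of column $j$ outside rows $0$ and $i$. Row $i$ is independent of $(y_j)_j$, so $(F_j(\cdot,y_j))_j$ is almost surely a relation of row $i$. By Lemma \ref{rigid}, this relation is determined by $y_0$ and also by $y_1$. These are independent, so it is a constant relation $(\bar\chi_{ij})_j$. As $i$ was arbitrary, $F_j$ is a scalar multiple of $\prod_{i\ge1}\bar\chi_{ij}$.
\end{proof}

\section{Reducing Theorem \ref{main} to bundles of groups}\label{reduction}

Subtracting $p_0$ from the pattern and shrinking $\Gamma$ does not affect Theorem \ref{main}. In this section and in Section \ref{bundles} we therefore assume that $p_0=0$ and that the groups $H_{0j}$ generate $\Gamma$. Then the groups $H_{ij}$, $j\ne i$, generate $\Gamma$ for each $i$.

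\subsection{The algebraic statement}

A \emph{bundle} over a $\Gamma$-system $(Z,\Pp)$ is a Borel family $(G_z)_{z\in Z}$ of countable abelian groups, with a Borel action of $\Gamma$ by isomorphisms $T^g:G_z\to G_{T^gz}$. Let $\Omega$ be the disjoint union of the sets $G_z\setminus\{0\}$. Equip it with the invariant measure $m$ that integrates counting measure on the fibres against $\Pp$. Fix Borel sections $\gamma_1,\gamma_2,\dots$ that exhaust every fibre, and let $\Omega_s$ be the set of nonzero values of $\gamma_1,\dots,\gamma_s$.

An \emph{$a$-relation} over $z$ is a tuple $(\omega_0,\dots,\omega_k)$ with
\[
\omega_j\in G_{T^{p_j(a)}z},\qquad\sum_{j=0}^kT^{-p_j(a)}\omega_j=0.
\]
Let $D^i_{a,s}\subset\Omega$ be the set of $i$-th entries of $a$-relations lying in $\Omega_s^{k+1}$.

A \emph{configuration} is a tuple $w=(z_0,\dots,z_k,\Sigma_w)$ with $\Sigma_w\subset\prod_jG_{z_j}$. The points $z_j=T^{p_j(a)}z$ and the set of $a$-relations over $z$ form a configuration $w(z,a)$. We say that \emph{the configurations converge to $\rho$} if the laws of $w(z,a)$ under $\Pp\times\nu_N$ converge to $\rho$. The test functions are products of bounded measurable functions of the individual $z_j$ and of finitely many indicators of events $(\gamma_{s_j}(z_j))_j\in\Sigma_w$. The limit $\rho$ is invariant under the diagonal action of $\Gamma$.

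\begin{Theorem}\label{alg}
Let $k\ge2$, let $Z$ be ergodic, let $(\nu_N)$ be ergodic, and suppose that the configurations converge to $\rho$. Assume the following.
\begin{enumerate}
\item[(A1)] Almost surely $\Sigma_w$ is a subgroup that projects injectively to each coordinate, and $\Sigma_w\ne0$ with positive probability.
\item[(A2)] For all $i,j,j'$ and $s$, the $\rho\times\nu_N$-probability that some $\omega\in\Sigma_w\cap\Omega_s^{k+1}$ has $\omega_j\in D^i_{a,s}$ and $\omega_{j'}\notin D^i_{a,s'}$ tends to zero as $N\to\infty$ and then $s'\to\infty$.
\end{enumerate}
Then, for some $i\ne j$, the space $\Omega$ contains an $H_{ij}$-invariant set of finite positive measure.
\end{Theorem}

The proof of Theorem \ref{alg} is postponed to Section \ref{bundles}.

We prove Theorem \ref{main} by induction on $k$. If $k=1$ and $\E(f_1\mid Z)=0$, then
\[
\|\E(f_0\,T^hf_1\mid Z)\|_{L^2}^2=\int_{X\times_ZX}(f_0\otimes\bar f_0)\,T^h(f_1\otimes\bar f_1),
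\]
and the mean ergodic theorem along $(\nu_N)$ gives the result. From now on $k\ge2$, and the theorem is assumed for all shorter patterns.

Put $\Delta_a(x)=(T^{p_j(a)}x)_{j=0}^k$ and fix a nonprincipal ultrafilter $\cU$. For a fibred system $(X,\xi)$, let $\Lambda\xi$ be the random measure on $X^{k+1}$ whose law is the $\cU$-limit of the laws of $\Delta_a\xi$. Here $a$ has law $\nu_N$ and is independent of $\xi$. The random measure $\Lambda\xi$ is stationary, and each of its marginals has the law of $\xi$.

Theorem \ref{main} says that, for every $\cU$ and every weakly mixing $\xi$, the measure $\Lambda\xi$ is almost surely a product. By the induction hypothesis it is $k$-independent.

\subsection{Sated extensions}

Write $x_{\hat\imath}$ for the tuple of all coordinates other than $x_i$. Let $\pi:(Y,\eta)\to(X,\xi)$ be an extension, let $\lambda=\Lambda\eta$, and put $x_i=\pi y_i$. For $f\in C(X)$ and $g\in C(X^k)$ consider the \emph{energies}
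\[
\E\big\|\E_\lambda(f(x_i)\mid y_{\hat\imath})\big\|_{L^2(\lambda)}^2,\qquad
\E\big\|\E_\lambda(g(x_{\hat\imath})\mid y_i)\big\|_{L^2(\lambda)}^2.
\]
They can only increase on passing to further extensions. Call $(X,\xi)$ \emph{sated} if no extension increases any of them. In that case, for every extension, almost surely
\begin{equation}\label{sated}
\E_\lambda(f(x_i)\mid y_{\hat\imath})=\E_\lambda(f(x_i)\mid x_{\hat\imath}),\qquad
\E_\lambda(g(x_{\hat\imath})\mid y_i)=\E_\lambda(g(x_{\hat\imath})\mid x_i)
\end{equation}
for all bounded measurable $f$ and $g$.

\begin{Lemma}\label{sate}
Every weakly mixing fibred system has a weakly mixing sated extension.
\end{Lemma}

\begin{proof}
Let $(Y,\eta)$ extend a weakly mixing system. The refinement $\eta'$ of Lemma \ref{refine} is again an extension. Taking the limits jointly, we have $\E(\Lambda\eta'\mid\Lambda\eta)=\Lambda\eta$. The quantity
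\[
\|\E_\lambda(f\mid y_{\hat\imath})\|^2=\sup_{h\in C(Y^k)}\int\big(2\,\mathrm{Re}(f\bar h)-|h|^2\big)\,d\lambda
\]
is a supremum of continuous affine functions of $\lambda$, and the same holds for the second energy. By Jensen's inequality, refinement does not decrease the energies. So their suprema can be approached by weakly mixing extensions.

Construct a tower of weakly mixing extensions. At step $t$, maximize one prescribed energy of the current system to within $2^{-t}$. Schedule infinitely often each index $i$ and each function in countable dense families of continuous functions from all stages. The inverse limit is weakly mixing. Each of its extensions also extends every stage, so it is sated.
\end{proof}

\subsection{Arrays}

Fix a weakly mixing sated system $(X,\xi)$. For a measure $\lambda$ on a product of $k+1$ spaces, define
\[
P_i^\lambda f=\E_\lambda\big(\E_\lambda(f(x_i)\mid x_{\hat\imath})\,\big|\,x_i\big).
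\]
This is a self-adjoint, positive semidefinite Markov operator. Its powers converge strongly to the conditional expectation $E_i^\lambda$ onto $\cA_i^\lambda$, the $\sigma$-algebra of events of $x_i$ that are also events of $x_{\hat\imath}$.

Let $\eta$ be a stationary random $k$-independent measure on $X^{k+1}$ whose marginals have the law of $\xi$. We regard $\lambda=\Lambda\eta$ as a measure on arrays $(x_{ij})$, obtained as the limit of $x_{ij}=T^{p_i(a)}x_j$. The law $\eta^i$ of row $i$ is distributed like $\eta$, and the law $\lambda^j$ of column $j$ is distributed like $\Lambda\xi$. Any $k$ columns are independent, since this holds before taking the limit. Let $\mathbf P_i$ be the operator $P_i^\lambda$, with whole rows as coordinates.

\begin{Lemma}\label{product}
Almost surely, for every $i$, every set $J$ of at most $k$ columns and all bounded $f_j$,
\[
\mathbf P_i\Big(\prod_{j\in J}f_j(x_{ij})\Big)=\prod_{j\in J}(P_i^{\lambda^j}f_j)(x_{ij}).
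\]
\end{Lemma}

\begin{proof}
Fix $j\in J$. Let $\eta'$ be the refinement of $\eta$ obtained by conditioning on the coordinates in $J\setminus\{j\}$. By independence, its $j$-th marginal equals that of $\eta$. So $\eta'$ is an extension of $\xi$ through coordinate $j$.

Take the limits $\lambda=\Lambda\eta$ and $\lambda'=\Lambda\eta'$ jointly. Then $\E(\lambda'\mid\lambda)=\lambda$, column $j$ has the same law under both, and the columns in $J\setminus\{j\}$ are constant under $\lambda'$. Apply \eqref{sated} to $\lambda'$, and average given $\lambda$. We find that under $\lambda$:
\begin{itemize}
\item conditioning a function of $x_{ij}$ on all the other rows, together with the columns in $J\setminus\{j\}$, is the same as conditioning on the rest of column $j$;
\item conditioning a function of the rest of column $j$ on row $i$, together with the columns in $J\setminus\{j\}$, is the same as conditioning on $x_{ij}$.
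\end{itemize}
Use the first statement, one factor at a time, for the inner conditional expectation in $\mathbf P_i$. Then use the second statement in the same way for the outer one.
\end{proof}

\begin{Lemma}\label{exact}
Almost surely $P_i^{\Lambda\xi}=E_i^{\Lambda\xi}$ for every $i$. Moreover, suppose that $\Lambda\xi$ is not almost surely a product, and let $\eta$ be its refinement from Lemma \ref{refine}. Then with positive probability the restriction of $\eta^0$ to $\bigotimes_j\cA_0^{\lambda^j}$ is not a product.
\end{Lemma}

\begin{proof}
Let $\eta$ be the refinement of $\Lambda\xi$ from Lemma \ref{refine}. The $k$-fold marginals of $\Lambda\xi$ are products of weakly mixing random measures, so $\eta$ has the same $k$-fold marginals. Fix $i$, and abbreviate $P_j=P_i^{\lambda^j}$ and $E_j=E_i^{\lambda^j}$.

Consider the multilinear form $\int f_0\otimes\dots\otimes f_k\,d\eta^i$. By Lemma \ref{product} and the self-adjointness of $\mathbf P_i$, applying $P_j$ to one factor has the same effect as applying $P_l$ to every other factor. Write $\equiv$ for ``has the same effect as'', and put $\Pi=P_0\cdots P_k$, each operator acting on its own factor. Then $P_j^2\equiv\Pi$. For $l\ne j$,
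\[
P_j\equiv P_l\prod_{n\ne j,l}P_n\equiv P_j\prod_{n\ne j,l}P_n^2\equiv P_j\Pi^{k-1}.
\]
Since $k\ge2$, iterating and passing to the limit gives
\begin{equation}\label{inter}
\int f_0\otimes\dots\otimes P_jf_j\otimes\dots\otimes f_k\,d\eta^i=\int E_0f_0\otimes\dots\otimes E_kf_k\,d\eta^i.
\end{equation}

Let $\mu$ be the law of $x_{ii}$. Given $\mu$, the random measures $\eta^i$ and $\lambda^i$ are independent. Indeed, before the limit the row is independent of $a$, while the column is a function of $\mu$ and $a$.

Let $\mathcal N_\mu$ be the closed subspace of those $f\in L^2(\mu)$ such that, almost surely given $\mu$, the function $f(x_{ii})$ is orthogonal under $\eta^i$ to the rest of row $i$. By \eqref{inter} and conditional independence, $P_i-E_i$ takes values in $\mathcal N_\mu$. On the other hand, $\Lambda\xi$ is an average of its refinements, which have the same marginals. Hence $\mathcal N_\mu\subset\ker P_i$ almost surely. Therefore $P_i^2=P_iE_i=E_i$, and so $P_i=E_i$.

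Finally, take $i=0$ and suppose that the restriction in the statement is almost surely a product. By \eqref{inter}, $P_0f\in\mathcal N_\mu$ for every $f$ of mean zero. So $P_0f=P_0^2f=0$. Together with $k$-independence, this makes $\lambda^0$ almost surely a product.
\end{proof}

For $\lambda=\Lambda\xi$, the first assertion shows that $\int\bigotimes f_i\,d\lambda=\int\bigotimes E_i^\lambda f_i\,d\lambda$. Consequently
\begin{equation}\label{mutual}
\cA_i^\lambda\subset\bigvee_{l\ne i}\cA_l^\lambda\qquad\text{for every }i.
\end{equation}

\begin{Lemma}\label{dichotomy}
In the setting of Lemma \ref{product}, almost surely the following holds for every $(\chi_j)_j\in\Rel(\eta^i)$. Either $E_i^{\lambda^j}\chi_j=\chi_j$ for all $j$, or $E_i^{\lambda^j}\chi_j=0$ for all $j$.
\end{Lemma}

\begin{proof}
Apply $\mathbf P_i$ to $\chi_j=c\prod_{l\ne j}\bar\chi_l$ and take norms. By Lemmas \ref{product} and \ref{exact}, the numbers $t_j=\|E_i^{\lambda^j}\chi_j\|$ satisfy $t_j=\prod_{l\ne j}t_l$. So they have a common value $t$ with $t=t^k$.
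\end{proof}

\subsection{Producing a relation}

\begin{Lemma}\label{toyoda}
Let $(u_{ij})_{0\le i,j\le k}$ be a random array in which any $k$ rows are independent, any $k$ columns are independent, and each entry is a function of the rest of its column. If the law $\eta^0$ of row $0$ is not a product, then $\Rel(\eta^0)$ is nontrivial.
\end{Lemma}

\begin{proof}
Let $y_j=(u_{2j},\dots,u_{kj})$ and $Y=(y_j)_j$. Each of $u_{0j}$ and $u_{1j}$ is independent of $y_j$, and given $y_j$ each determines the other. So $u_{0j}=\sigma_{y_j}(u_{1j})$ for a measure preserving isomorphism $\sigma_{y_j}$. Rows $0$ and $1$ are each independent of $Y$, so $\prod_j\sigma_{y_j}$ carries the law of row $1$ to $\eta^0$. Hence, for \emph{any} coupling of two copies $Y,Y'$, the maps
\[
\theta_j=\sigma_{y_j}\sigma_{y_j'}^{-1},
\]
acting coordinatewise, almost surely preserve $\eta^0$.

Let $\Theta_j$ be the law of $\theta_j$ when $y_j$ and $y_j'$ are independent. For bounded $g$ and $g'$, consider the operator
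\begin{equation}\label{HS}
f\mapsto\iint g(y_j)g'(y_j')\,f\circ\theta_j\,dy_j\,dy_j'.
\end{equation}
Since $u_{0j}$ and $u_{1j}$ are independent, it is a product of two operators with the bounded kernels $\E(g\mid u_{0j},u_{1j})$ and $\E(g'\mid u_{0j},u_{1j})$. So it is compact, and for $g=g'=1$ it is $f\mapsto\int f$. In particular, only constants are invariant under $\Theta_j$-almost every map. Because rows $0$ and $1$ are independent, the same conclusion holds for functions of row $0$ and the maps $(\theta_j)_j$ arising from independent $Y,Y'$.

Fix $j\ge1$. Couple $Y$ and $Y'$ so that they agree outside columns $0$ and $j$ and are conditionally independent given their common part. By the independence of $k$ columns, $\theta_0$ has law $\Theta_0$ and $\theta_j$ has law $\Theta_j$. All other $\theta_l$ are the identity.

Let $V$ be the closed span of the functions $\E(f_1(u_{01})\cdots f_k(u_{0k})\mid u_{00})$. It contains a nonconstant function, since $\eta^0$ is $k$-independent and not a product. Composing one of these functions with $\theta_0$ amounts to composing $f_j$ with $\theta_j$. Thus $V$ is invariant. Using $j=1$ for one map and $j=2$ for another, we see that $\Theta_0\times\Theta_0$-almost every pair of maps commutes on $V$.

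The operators \eqref{HS} for column $0$ therefore restrict to a commuting family of compact operators on $V$, closed under adjoints. Choose a nonconstant joint eigenvector $\chi_0$. It is then an eigenvector of almost every $\theta_0$. Its modulus is invariant, so we may take $|\chi_0|=1$.

The function $F=\E(\chi_0\mid u_{01},\dots,u_{0k})$ is nonzero because $\chi_0\in V$. For each $j\ge1$, composing its $j$-th variable with almost any $\theta_j$ multiplies it by a unimodular scalar. Hence $|F|$ is constant, and the ratios $F(u,v)/F(u,v')$ do not depend on the $j$-th variable $u$. It follows that $F=c\prod_{j\ge1}\bar\chi_j$, where $c\ne0$ and each $\chi_j$ is a unimodular eigenvector of almost every $\theta_j$.

Now $\prod_{j=0}^k\chi_j$ has integral $c\ne0$. It is an eigenvector of the $\eta^0$-preserving maps $(\theta_j)_j$ arising from independent $Y,Y'$. The eigenvalues must therefore be $1$, so the product is constant.
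\end{proof}

\subsection{A proof of Theorem \ref{main}}

\begin{proof}[Proof of Theorem \ref{main} assuming Theorem \ref{alg}]
Suppose that, for some $\cU$ and some weakly mixing $\xi$, the measure $\Lambda\xi$ is not almost surely a product. By Lemma \ref{sate} we may assume that $\xi$ is sated. Let $\eta$ be the weakly mixing refinement of $\Lambda\xi$. By the induction hypothesis, any $k$ rows of $\Lambda\eta$ are independent.

Let $(Z,\Pp)$ be the space of probability measures on $X^{k+1}$, with the law of $\eta$. For $z\in Z$, let $\mu_z$ be its $0$-th marginal, and let $G_z$ be the group of $0$-th entries of $\Rel(z)$, written additively. By Lemma \ref{rigid}, $G_z$ is an orthonormal system in $L^2(\mu_z)$. The Lusin--Novikov theorem provides countably many Borel sections. With $T^g\chi=\chi\circ T^{-g}$, this is a bundle.

Take the joint $\cU$-limit $(z_0,\dots,z_k,\lambda^0)$ of the points $T^{p_j(a)}z$ and the measure $\Delta_a\mu_z$. It consists of the laws of the rows and of column $0$ in $\Lambda\eta$. By orthonormality, the indicator that $(\omega_j)_j$ is an $a$-relation equals $|\int\bigotimes_j\omega_j\,d(\Delta_a\mu_z)|$. So along $\cU$ the configurations converge to the law $\rho$ of $(z_0,\dots,z_k,\Sigma)$, where
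\[
\Sigma=\Rel(\lambda^0)\cap\prod_jG_{z_j}.
\]

Restrict each entry $x_{ij}$ of the array to $\cA_i^{\lambda^j}$. By \eqref{mutual} and Lemma \ref{exact}, Lemma \ref{toyoda} applies with positive probability. By Lemma \ref{split}, the resulting relation extends to a matrix, whose column $0$ is a nonzero element of $\Sigma$. With Lemma \ref{rigid}, this gives (A1). Lemmas \ref{dichotomy} and \ref{split} also show that almost surely
\begin{equation}\label{closed}
\text{every }\chi\in G_{z_i}\text{ with }E_i^{\lambda^0}\chi=\chi\text{ is the $i$-th entry of an element of }\Sigma.
\end{equation}

To verify (A2), form a second array. Apply $\Lambda$ to the $k$-independent random measure $\lambda^0$, carrying the labels $z_j$ along in the limit. Every labelled row and column of this array is distributed like $(z_0,\dots,z_k,\lambda^0)$. Let $\omega$ belong to the group $\Sigma$ of row $i$, and suppose that $\omega_j$ occurs in a relation of column $j$. By Lemma \ref{dichotomy}, $\omega_{j'}$ is fixed by the operator $E_i$ of column $j'$. By \eqref{closed}, it occurs in the group $\Sigma$ of that column. Before the limit, row $i$ has law $\rho$ and is independent of $a$. Hence (A2) holds, with the limit in $N$ taken along $\cU$.

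It remains to obtain an ergodic base and ordinary limits. Decompose $\Pp$ into ergodic components $\Pp_e$, and $\rho$ accordingly. Consider the probabilities that define convergence of configurations, for a countable determining family of test functions, and those occurring in (A2). They form countably many bounded sequences of functions of $e$, linear in $\nu_N$. Along $\cU$ they converge weakly in $L^2(de)$. By Mazur's lemma, there are convex combinations $\nu_N'$ of the $\nu_{N'}$, $N'\ge N$, along which they all converge for almost every $e$. The sequence $(\nu_N')$ is ergodic. The limits in (A2) decrease in $s'$ and their integrals tend to zero. So the hypotheses of Theorem \ref{alg} hold for a set of components of positive measure.

Choose such a component over which the extension with fibres $\mu_z$ is weakly mixing, as almost every component is. Let $S\subset\Omega$ be the $H_{ij}$-invariant set given by Theorem \ref{alg}. The function
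\[
(z,x,x')\mapsto\sum_{\chi\in S\cap G_z}\chi(x)\overline{\chi(x')}
\]
on the relative product is $H_{ij}$-invariant, has squared norm $m(S)\in(0,\infty)$, and has mean zero on each fibre. This contradicts weak mixing.
\end{proof}

\section{Proofs of the multiple ergodic theorems}\label{applications}

Given a pattern with $k+1$ terms, a \emph{limit joining} of $(X,\mu)$ is a subsequential limit of the measures $\int\Delta_a\mu\,d\nu_N(a)$. It is invariant under the diagonal action of $\Gamma$.

\begin{Lemma}\label{unique}
Suppose that $(\nu_N)$ is ergodic and that every $H_{ij}$ acts ergodically on $X$. Let $\lambda$ be a limit joining, let $Y$ be a factor of $X$, and let $\lambda'$ be the relatively independent lift to $X^{k+1}$ of the restriction of $\lambda$ to $Y^{k+1}$. Assume that, for every $H_{ij}$, all diagonally $H_{ij}$-invariant functions in $L^2(\lambda')$ are $Y^{k+1}$-measurable. Then $\lambda=\lambda'$.
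\end{Lemma}

\begin{proof}
Apply Lemma \ref{tower} to $X\to Y$. By Theorem \ref{main}, $\lambda$ is the relatively independent lift of its restriction to $D^{k+1}$. So it suffices to prove that $\lambda=\lambda'$ on $D_\beta^{k+1}$ for every $\beta$. Limit steps are immediate.

Suppose this holds for $\beta$, and let $D_{\beta+1}\to D_\beta$ be compact for $H=H_{ij}$. As $H$ is ergodic, $L^2(D_{\beta+1})\ominus L^2(D_\beta)$ is generated over $L^\infty(D_\beta)$ by the entries of relatively orthonormal vectors $F$ satisfying $T^hF=U_hF$ for $h\in H$. Here $U_h$ is a $D_\beta$-measurable unitary matrix. Such a vector is bounded, since $|F|$ is invariant.

Let $\mathbf F$ be a tensor product of $k+1$ factors, each such a vector or the constant $1$, and not all constant. Put $W=\E_\lambda(\mathbf F\mid D_\beta^{k+1})$. Then $\mathbf F$ and $W$ transform under $H$ by the same unitary cocycle. So the pointwise inner product $\langle\mathbf F,W\rangle$ is $H$-invariant in $L^2(\lambda')$, and is therefore $Y^{k+1}$-measurable. Given $D_\beta^{k+1}$, it has $\lambda'$-mean $0$ and variance $|W|^2$. Hence $W=0$, which proves the claim for $\beta+1$.
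\end{proof}

For commuting $\Z^r$-actions $T_1,\dots,T_k$, write $A_N(f)=\int\prod_jT_j^af_j\,d\nu_N(a)$. Then $\langle A_N(f),A_N(g)\rangle$ is a correlation average for the \emph{doubled pattern}, which has the $2k$ terms $T_j^a$ and $T_j^{a'}$, with the ergodic sequence $\nu_N\times\nu_N$. Each of its difference groups contains one of the actions $T_i$ or $T_iT_j^{-1}$.

\begin{proof}[Proof of Theorem \ref{thmBB}]
Assume \eqref{BB}. Each $T_j$ is ergodic, so all difference groups of the doubled pattern are ergodic. The eigenspaces of an ergodic subgroup are one-dimensional and invariant under the whole group. Hence all these subgroups have the same Kronecker factor $Y$.

If $f_j$ is an eigenfunction of $T_j$ with eigenvalue $\theta_j$, then
\[
A_N(f)=\prod_jf_j\cdot\int e\Big(a\cdot\sum_j\theta_j\Big)\,d\nu_N(a).
\]
Ergodicity of the product action shows that $\sum_j\theta_j=0$ only if all $f_j$ are constant. So \eqref{JE} holds on $Y$, and every limit joining of the doubled pattern restricts to product measure on $Y^{2k}$.

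Its lift is $\mu^{\otimes2k}$. The invariant functions of this measure under any of the difference groups are spanned by products of eigenfunctions. By Lemma \ref{unique}, every limit joining is $\mu^{\otimes2k}$. Thus $\|A_N(f)\|_{L^2}\to0$ whenever some $f_j$ has mean zero, and \eqref{JE} follows by multilinearity.

Conversely, assume \eqref{JE}. Taking all functions but one equal to $1$ shows that each $T_j$ is ergodic. Taking all but two equal to $1$ and integrating shows, by the mean ergodic theorem along $(\nu_N)$, that $T_iT_j^{-1}$ is ergodic. If the product action were not ergodic, there would be eigenvalues $\theta_j$ of $T_j$, not all zero, with sum zero. Their eigenfunctions would violate \eqref{JE}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corWeyl}]
For (ii)$\Rightarrow$(i), apply Theorem \ref{thmBB} to the $\Z^k$-actions $(n_1,\dots,n_k)\mapsto T_j^{n_j}$. They satisfy \eqref{BB} when every $T_j$ is ergodic. For the converse, let every $T_j$ be the rotation by $\theta$ on the closure of $\Z\theta$ in $\T^k$, and take $f_j(x)=e(x_j)$.
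\end{proof}

\begin{proof}[Proof of Theorem \ref{thmNil}]
We use three results of Frantzikinakis and Kra \cite{FKr}, valid under our hypotheses.
\begin{itemize}
\item All ergodic elements of the group have the same Host--Kra seminorms $\|\cdot\|_{U^s}$.
\item The right-hand side $A(f)$ of \eqref{same} exists, and $\|A(f)\|_{L^2}\le\min_j\|f_j\|_{U^k}$ when all $|f_j|\le1$.
\item The factor $\cZ_k$ is an inverse limit of $k$-step nilmanifolds on which the $T_j$ act by translations.
\end{itemize}
Define a joining $\lambda'$ of $2k$ copies of $X$ by $\int\bigotimes f_j\otimes\bigotimes\bar g_j\,d\lambda'=\langle A(f),A(g)\rangle$. It is the relatively independent lift of its restriction to $\cZ_k^{2k}$. By assumption, that restriction agrees with the restriction of every limit joining of the doubled pattern.

Let $R$ be one of the $T_i$ or $T_iT_j^{-1}$. Let $F$ be a tensor product of $2k$ functions bounded by $1$, and let $f$ be one of its factors. The squared norm of the projection of $F$ to the $R$-invariant functions in $L^2(\lambda')$ equals
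\[
\lim_{M\to\infty}\frac1M\sum_{h\le M}\int\bar F\,R^hF\,d\lambda'
\le\limsup_{M\to\infty}\frac1M\sum_{h\le M}\|\bar f\,R^hf\|_{U^k}\le\|f\|_{U^{k+1}}^2.
\]
This vanishes if $\E(f\mid\cZ_k)=0$. So Lemma \ref{unique} applies with $Y=\cZ_k$, and every limit joining equals $\lambda'$. Hence $\|A_N(f)\|_{L^2}\to\|A(f)\|_{L^2}=0$ whenever some $f_j$ is orthogonal to $\cZ_k$. This proves the first assertion.

For continuous functions on a $k$-step nilmanifold, $n\mapsto\prod_jf_j(T_j^nx)$ is a $k$-step nilsequence for every $x$. The second assertion follows by dominated convergence and approximation.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corFlow}]
The actions in \eqref{BB} have countably many eigenvalues. So their restrictions to $\epsilon\Z^r$ are ergodic for all but countably many $\epsilon$. Let $\nu_t$ be the law of $\lfloor ts/\epsilon\rfloor$, with $s$ sampled from $\sigma$ and integer parts taken coordinatewise. Write $e(\theta\cdot\lfloor y\rfloor)=e(\theta\cdot y)e(-\theta\cdot\{y\})$ and approximate the last factor by trigonometric polynomials. The decay of $\hat\sigma$ then shows that $(\nu_t)$ is ergodic along every sequence $t\to\infty$. Apply Theorem \ref{thmBB}. By strong continuity of the actions, the error from discretizing tends to zero with $\epsilon$, uniformly in $t$.
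\end{proof}

\section{Relations in a bundle of groups}\label{bundles}

This section proves Theorem \ref{alg}. By (A1), $\Sigma_w$ defines isomorphisms $\phi_w^{ij}$ between its projections to $G_{z_i}$ and $G_{z_j}$. We call these maps \emph{transports}. They are equivariant: $\phi^{ij}_{T^gw}T^g=T^g\phi_w^{ij}$.

We first find an invariant set on which transports are everywhere defined, and then map it to a locally compact abelian group. This lets us replace the limiting relations by exact identities in a Noetherian module.

Throughout, $a$ has law $\nu_N$, and ``with high probability'' refers to $N\to\infty$. Call an $a$-relation \emph{short} if it lies in $\Omega_{s_N}^{k+1}$. If $s_N\to\infty$ slowly enough, convergence of configurations and (A1) give the following for every $s$.
\begin{enumerate}
\item[(S1)] With high probability in $(z,a)$, no element of $\Omega_s$ occupies the same position in two short relations over $z$.
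\item[(S2)] The probability that some short relation over $z$ has one entry in $\Omega_s$ and another outside $\Omega_{s'}$ tends to zero as $N\to\infty$ and then $s'\to\infty$.
\end{enumerate}
Let $h_a^i$ be the indicator of the set of $i$-th entries of short relations. Discard the short relations that share an entry, in the same position, with another. The remaining ones define measure preserving partial bijections $v_a^{ij}:\omega_i\mapsto\omega_j$ of $\Omega$. By (S1) and (S2), both $h_a^i$ and $v_a^{ij}$ are asymptotically $\Gamma$-equivariant in measure.

\subsection{Making the transports total}

For $\omega\in G_z\setminus\{0\}$, define
\[
Q^{ij}f(\omega)=\E\big(f(\phi_w^{ij}\omega)\,\big|\,z_i=z\big),
\]
where an undefined term counts as zero. This is a positivity preserving contraction of $L^2(\Omega)$ that commutes with $\Gamma$, and its adjoint is $Q^{ji}$. Put
\[
K_i=\prod_{j\ne i}Q^{ij}Q^{ji},\qquad Q=\frac1{k+1}\sum_iK_iK_i^*,
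\]
with the factors of $K_i$ in any fixed order.

Let $\Pi f(z)$ denote the sum of $f$ over the fibre at $z$. By the mean ergodic theorem, $z_i$ and $z_j$ are relatively independent over the $H_{ij}$-invariant sets. So for $f\ge0$, the function $\Pi Q^{ij}f$ is at most the conditional expectation of $\Pi f$ onto those sets. For fixed $i$, the product of these commuting conditional expectations is the integral, because the $H_{ij}$ generate $\Gamma$ and $Z$ is ergodic. Thus $\Pi Qf\le\int f\,dm$. Consequently $Q$ has a symmetric kernel $q$ with
\begin{equation}\label{kernel}
\sum_{\omega\in G_z\setminus\{0\}}q(\omega,\omega')\le1,
\end{equation}
and $Q1_{\Omega_s}$ is a Hilbert--Schmidt operator for each $s$.

Let $\Omega^i$ be the set of $\omega$ that have positive conditional probability of being an $i$-th entry of $\Sigma_w$, and let $\Omega^*=\bigcup_i\Omega^i$. If $f\geq0$ is positive on $\Omega^j$, then $Q^{ij}f$ is positive on $\Omega^i$. So $Qf>0$ on $\Omega^*$ for every strictly positive $f\in L^2(\Omega)$.

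Call a subset of $\Omega^*$ \emph{saturated} if it is $\Gamma$-invariant and, almost surely, contains all or none of the entries of each nonzero element of $\Sigma_w$.

\begin{Lemma}\label{atoms}
The $\sigma$-algebra of saturated sets is atomic. On each atom, $h_a^i$ is with high probability arbitrarily close in measure to one of the constants $0$ and $1$.
\end{Lemma}
\begin{proof}
Fix a strictly positive $f\in L^2(\Omega)$. The set $\{Q(hf):0\le h\le1\}$ is precompact in $L^2$, since $Q1_{\Omega_s}$ is compact and $1_{\Omega_s}f\to f$. If $h$ is the indicator of a saturated set, then $hQf=Q(hf)$. So these indicators form a precompact set for convergence in measure on $\Omega^*$, which forces atomicity.

By (A2) and (S2), with high probability $h_a^i$ takes the same value at all entries of each element of $\Sigma_w\cap\Omega_s^{k+1}$. So multiplication by $h_a^i$ asymptotically commutes with every $Q^{jl}$, and
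\[
\|h_a^iQf-Q(h_a^if)\|_{L^2}\to0\quad\text{in probability}.
\]
Hence the laws of $h_a^i$ are precompact for convergence in measure on $\Omega^*$. Every limit law is supported on indicators of saturated sets.
\end{proof}

By (A1), there is an atom $\cO$ such that $\Sigma_w$ meets $\cO^{k+1}$ with positive probability. By ergodicity, almost every fibre $\cO_z=\cO\cap G_z$ is nonempty. Lemma \ref{atoms} shows that, on the event that $\Sigma_w$ meets $\cO^{k+1}$, every transport restricts to a bijection
\[
\phi_w^{ij}:\cO_{z_i}\to\cO_{z_j}.
\]

Condition $\nu_N$ on the set of $a$ for which $h_a^0$ is closer to $1$ than to $0$ on $\cO$. The configurations then converge to $\rho$ conditioned on the above event. We keep the same notation for the conditioned objects, remembering that the new $\nu_N$ are bounded by a constant times the original ones. On $L^2(\cO)$, conditioning multiplies all $Q^{ij}$ by the same constant. So $Q$ is now a Markov operator on $\cO$, and \eqref{kernel} holds up to a constant factor. We will use repeatedly that
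\begin{equation}\label{zeroone}
\text{a subset of $\cO$ invariant under $\Gamma$ and the transports is null or conull.}
\end{equation}

\subsection{A locally compact model}

Write $\phi_{w,j}=\phi_w^{0j}$.

\begin{Lemma}\label{model}
There are a second countable locally compact abelian group $L$, a homomorphism $\tau:\Gamma\to L$ and a measurable map $\iota:\cO\to L$ carrying $m$ to a Haar measure, with the following property. After adjoining to $w$ labels $u_j(w)\in L$ that are unchanged by the action of $\Gamma$, we have almost everywhere
\[
\iota(T^g\omega)=\iota(\omega)+\tau(g),\qquad\iota(\phi_{w,j}\omega)=\iota(\omega)+u_j(w).
\]
\end{Lemma}

\begin{proof}
\emph{Commutation.} Let $v_a=v_a^{ll'}$ and $g=p_{l'}(a)-p_l(a)$. Take $w$ independently of $a$, and $\omega\in\cO_{z_i}\cap\Omega_s$. With high probability, $\omega$ is the $l$-th entry of a short relation in $\cO^{k+1}$. Apply the transport $\phi^{ij}$ of the appropriate translate of $w$ to each entry. By additivity and equivariance, the result is an $a$-relation. It is short with high probability, by (S2) and the invariance of $\rho$. So (S1) gives
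\begin{equation}\label{square}
v_a\,\phi_w^{ij}\omega=\phi^{ij}_{T^gw}\,v_a\omega\qquad\text{with high probability}.
\end{equation}
Put $V_af=f\circ v_a$, extended by zero. Averaging \eqref{square} over $w$ shows that $V_a$ asymptotically commutes with every $Q^{ij}$, and hence with $Q$. This holds strongly and in probability.

\emph{Compactness.} Let $\kappa(\omega)=q(\omega,\cdot)\in L^1(\cO)$. Let $\cB_0$ be the $\sigma$-algebra generated by $\kappa$, or equivalently by the range of $Q$. It is $\sigma$-finite and $\Gamma$-invariant. By symmetry of $q$, the map $\kappa$ takes values in $L^1(\cB_0)$.

Consider the real $f\in L^2(\cO)$ for which the laws of $V_af$ are precompact, with all limit laws supported in $L^2(\cB_0)$. They form a closed linear sublattice that is stable under $f\mapsto\min(f,1)$. This sublattice contains the real functions in the range of $Q$: we have $\|V_aQf-QV_af\|\to0$, and the laws of $QV_af$ are precompact by (S2) and \eqref{kernel}. So it contains all real functions in $L^2(\cB_0)$.

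Pass to a subsequence along which all the operators $V_a^{ll'}$ converge in law on $L^2(\cB_0)$, jointly with the configurations. The limits are isometries that respect the lattice operations and truncation, and those for $ll'$ and $l'l$ are mutually inverse. They are therefore induced by automorphisms of the measure algebra of $(\cO,\cB_0,m)$. These automorphisms commute with $\Gamma$ and with $Q$.

Let $u_j$ be the automorphism obtained from $v_a^{0j}$. Before the limit the operators depend only on $a$. So the labels $u_j$ are independent of each individual $z_i$, and the labelled $\rho$ is invariant when $\Gamma$ fixes the labels. Passing to the limit in the definition of $V_a^{0j}$ gives
\begin{equation}\label{label}
f(\phi_{w,j}\omega)=(f\circ u_j)(\omega)\qquad\text{for }f\in L^2(\cB_0).
\end{equation}
Apply such an $f$ to both sides of \eqref{square}, with $i=0$, and use \eqref{label}. In the limit, $u_j$ commutes with an independent copy of each $u_l$.

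\emph{Transitivity.} Let $L$ be the closed subgroup of the Polish automorphism group generated by $\Gamma$ and the supports of the laws of the $u_j$. It is abelian and commutes with $Q$. So $\kappa$ intertwines it with its continuous action on $L^1(\cB_0)$, and that action preserves $\kappa_*m$.

The operator $Q$ is an average of compositions of transports. By \eqref{label}, for almost every $\omega$ the probability measure $q(\omega,\cdot)\,m$ is therefore carried by $\kappa^{-1}(L\kappa(\omega))$. Thus some orbit, which is a Borel set, has a preimage of positive measure. By \eqref{zeroone}, that preimage is conull.

An element of the abelian group $L$ that fixes one point of this orbit fixes all of them, and so is the identity. Identifying the orbit with $L$, we obtain $\iota$. The measure $\iota_*m$ is nonzero, $\sigma$-finite and translation invariant. By the Weil--Mackey theorem \cite{Ma}, a Polish group carrying such a measure is locally compact, and the measure is a Haar measure.
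\end{proof}

\subsection{Exact relations}

Let $\mathcal C$ be the group of fibre preserving bijections of $\cO$, modulo null sets, that commute with $\Gamma$ and with almost every transport. For $\psi\in\mathcal C$, the function $\iota(\psi\omega)-\iota(\omega)$ is invariant. So it is a constant $\delta(\psi)$, and $\delta:\mathcal C\to L$ is a homomorphism.

The preimage under $\delta$ of a compact set is finite. Indeed, by \eqref{zeroone}, distinct elements of $\mathcal C$ differ almost everywhere. Take a set of positive measure that meets each fibre at most once and has relatively compact image under $\iota$. The elements in question map it to disjoint sets of equal measure inside one set of finite measure.

\begin{Lemma}\label{psi}
There are a compact set $K\subset L$ and a set $E\subset\Z^r$ with $\limsup_N\nu_N(E)>0$ such that the following holds. For every $a\in E$ there are $\psi_{a,1},\dots,\psi_{a,k}\in\mathcal C$ with
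\begin{equation}\label{rel}
\omega+\sum_{j=1}^k\psi_{a,j}\omega=0\quad\text{for almost every }\omega\in\cO,\qquad
\delta(\psi_{a,j})\in K-\tau(p_j(a)).
\end{equation}
\end{Lemma}

\begin{proof}
Choose a compact $K_0\subset L$ such that $\Sigma_w$ meets $(\iota^{-1}K_0)^{k+1}$ with positive probability, and put $K=K_0-K_0$. Call $\omega\in\cO$ \emph{good for $a$} if there is exactly one $a$-relation $(\omega,\omega_1,\dots,\omega_k)\in\cO^{k+1}$ with $\iota(\omega_j)-\iota(\omega)\in K$ for all $j$.

The set $\iota^{-1}(K_0+K)$ has finite measure. With high probability, no two $a$-relations with entries in this set have the same first entry. With probability bounded below, there is an $a$-relation with entries in $\iota^{-1}K_0$. So the set $E$ of those $a$ for which the good points have positive measure satisfies $\limsup\nu_N(E)>0$.

For fixed $a$, the good set is $\Gamma$-invariant. It is also invariant under transports. To see this, apply $\phi_{T^{p_j(a)}w,l}$ to the $j$-th entry, for each $j$. This maps $a$-relations in $\cO^{k+1}$ bijectively to $a$-relations, and adds the same element $u_l(w)$ to every $\iota(\omega_j)$. By \eqref{zeroone}, almost every point is good for each $a\in E$.

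Define $\psi_{a,j}\omega=T^{-p_j(a)}\omega_j$. By uniqueness, this map commutes with $\Gamma$ and the transports. It therefore shifts $\iota$ by a constant, which lies in $K-\tau(p_j(a))$. The number of preimages of a point is also constant, by \eqref{zeroone}. That number is $1$, because $\iota_*m$ is translation invariant. So $\psi_{a,j}\in\mathcal C$.
\end{proof}

\subsection{A proof of Theorem \ref{alg}}

\begin{proof}[Proof of Theorem \ref{alg}]
We return to the original, unconditioned sequence $(\nu_N)$, for which $\limsup\nu_N(E)>0$ still holds. Whenever we partition $E$ into finitely many sets, we keep a piece with this property.

\emph{Passing to a field.} Let $\Psi$ be the group generated by the $\psi_{a,j}$. Both $\delta(\Psi)$ and $\tau(\Gamma)$ lie in a compactly generated open subgroup of $L$. By the structure theorem for such groups, this subgroup admits a continuous proper homomorphism to a Euclidean space. Let $\bar\delta$ and $\bar\tau$ denote the compositions with it.

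Then $\bar\delta$ has finite kernel and discrete image on $\Psi$. So $\Psi$ is finitely generated with finite commutator subgroup, and it has a central free abelian subgroup $A$ of finite index. We identify $A$ with the lattice $\bar\delta(A)$ in its real span $A_\R$. Partitioning $E$, we may write $\psi_{a,j}=c_j\alpha_{a,j}$ with fixed $c_j\in\Psi$ and with $\alpha_{a,j}\in A$. Put $c_0=\alpha_{a,0}=1$.

For $\mathbf r=\sum_\psi r_\psi\psi\in\Z[\Psi]$, let $\mathbf r\omega=\sum_\psi r_\psi\,\psi\omega$, computed in the fibre of $\omega$. Transports are additive and injective, so by \eqref{zeroone} the set $\{\mathbf r\omega=0\}$ is null or conull. The elements $\mathbf r$ for which it is conull form a right ideal $I$. In the $\Z[A]$-module $\Z[\Psi]/I$ the classes $m_j$ of $c_j$ are nonzero, and \eqref{rel} reads
\[
\sum_{j=0}^k\alpha_{a,j}m_j=0\qquad(a\in E).
\]

Let $M$ be the submodule generated by the $m_j$. Let $\mathfrak p$ be a minimal prime in its support, and let $F$ be the fraction field of $\Z[A]/\mathfrak p$. Since $\Z[A]$ is Noetherian, $\mathfrak p$ is the annihilator of some element $\mathbf r+I$ of $M$. By Nakayama's lemma, $M\otimes F\ne0$. Applying a nonzero linear functional, we obtain $e_0,\dots,e_k\in F$, not all zero, with
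\begin{equation}\label{field}
\sum_{j=0}^ke_j\alpha_{a,j}=0\quad\text{in }F\qquad(a\in E).
\end{equation}
Let $A_1$ be the kernel of $A\to F^\times$. We claim that
\begin{equation}\label{claim}
\bar\tau(H_{ij})\text{ lies in the real span of }A_1\text{ for some }i\ne j.
\end{equation}

\emph{Proof of the claim.} Put $B=A^{k+1}$ and $B_\R=A_\R^{k+1}$, and define
\[
b(a)=(\alpha_{a,j})_j\in B,\qquad t(a)=(-\bar\tau(p_j(a)))_j.
\]
By \eqref{rel}, $b(a)-t(a)$ is bounded on $E$. By \eqref{slab}, the homomorphism $t$ must take values in $B_\R$. Partitioning $E$ again, we may assume that $b(a)-t(a)$ lies in a closed ball $\mathcal D\subset B_\R$ whose diameter is less than half the length of every nonzero vector of $B$.

Let $R\subset F$ be the ring generated by the $e_j$ and the image of $A$. It is a finitely generated domain. So its countably many maximal ideals have finite residue fields and intersect in zero. Thus $R$ embeds in the compact ring $\hat R=\prod_{\mathfrak m}R/\mathfrak m$. Form the compact metrizable abelian group
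\[
\mathcal K=\big((\hat R^\times)^{k+1}\times B_\R\big)\big/B,
\]
where $B$ is embedded diagonally, and let $\varphi(a)\in\mathcal K$ be the class of $(1,-t(a))$. Let $C\subset\mathcal K$ be the image of the compact set
\[
\Big\{y\in(\hat R^\times)^{k+1}:\sum_je_jy_j=0\Big\}\times\mathcal D.
\]
For $a\in E$, the point $\varphi(a)$ is also the class of $(b(a),b(a)-t(a))$, so it lies in $C$ by \eqref{field}. As $C$ is closed and $(\nu_N)$ is ergodic, $C$ has positive measure for the Haar measure of $\overline{\varphi(\Z^r)}$.

By continuity of translation in $L^1$, whenever $\varphi(a)$ is close enough to $0$, the set $C$ contains a progression $x+n\varphi(a)$, $0\le n\le k$. This applies to a syndetic set of $a\in\Z^r$. Represent the terms of the progression by points $(y^{(n)},d_n)$ of the displayed compact set. Then there are $b_n\in B$ with
\[
y^{(n)}=y^{(0)}b_n,\qquad b_n=d_n-d_0+n\,t(a).
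\]
The second differences of the $b_n$ are lattice vectors of length at most twice the diameter of $\mathcal D$, so they vanish. Hence, written multiplicatively, $b_n=(\beta_0^n,\dots,\beta_k^n)$, where $(\beta_j)_j=b_1$ is within a fixed distance of $t(a)$. We obtain
\[
\sum_{j=0}^ke_jy_j^{(0)}\beta_j^n=0\quad\text{in }\hat R\qquad(0\le n\le k).
\]
The $y_j^{(0)}$ are units, so Vandermonde's determinant gives $e_l\prod_{i<j}(\beta_j-\beta_i)=0$ for every $l$. This identity holds in the domain $R$. Thus $\beta_i\beta_j^{-1}\in A_1$ for some $i\ne j$.

We have shown that, for every $a$ in a syndetic set, one of the vectors $\bar\tau(p_i(a)-p_j(a))$ lies within a fixed distance of the span of $A_1$. Bounded neighbourhoods of finitely many proper subspaces cannot cover a syndetic set. This proves \eqref{claim}.

\emph{Conclusion.} By \eqref{claim}, there is a compact $K'\subset L$ such that for each $h\in H_{ij}$ we can choose $\alpha_h\in A_1$ with $\delta(\alpha_h)+\tau(h)\in K'$. Since $\alpha_h-1\in\mathfrak p$ annihilates $\mathbf r+I$, we have
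\[
T^h(\mathbf r\omega)=\mathbf r(T^h\omega)=\mathbf r(\alpha_hT^h\omega)\qquad\text{almost everywhere}.
\]
Choose a compact $K''\subset L$ of positive Haar measure, and let $S=\mathbf r(\iota^{-1}K'')$. Since $\mathbf r\notin I$, this is a subset of $\Omega$ of positive measure. Every translate $T^hS$, $h\in H_{ij}$, is contained in $\mathbf r(\iota^{-1}(K'+K''))$. That set has finite measure, because a fibre preserving map does not increase $m$. Hence $\bigcup_{h\in H_{ij}}T^hS$ is the required invariant set.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Au} T.~Austin, \emph{On the norm convergence of non-conventional ergodic averages}, Ergodic Theory Dynam. Systems 30 (2010), 321--338.
\bibitem{BB} D.~Berend and V.~Bergelson, \emph{Jointly ergodic measure-preserving transformations}, Israel J. Math. 49 (1984), 307--314.
\bibitem{BHK} V.~Bergelson, B.~Host and B.~Kra, \emph{Multiple recurrence and nilsequences}, Invent. Math. 160 (2005), 261--303.
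\bibitem{BLS} V.~Bergelson, A.~Leibman and Y.~Son, \emph{Joint ergodicity along generalized linear functions}, Ergodic Theory Dynam. Systems 36 (2016).
\bibitem{Bo} J.~Bourgain, \emph{On the maximal ergodic theorem for certain subsets of the integers}, Israel J. Math. 61 (1988), 39--72.
\bibitem{DMW} L.~Daskalakis, M.~Mirek and M.~Wierdl, \emph{Pointwise ergodic theorems along sequences of intermediate growth}, arXiv:2609.13626.
\bibitem{dJR} A.~del Junco and D.~Rudolph, \emph{On ergodic actions whose self-joinings are graphs}, Ergodic Theory Dynam. Systems 7 (1987), 531--557.
\bibitem{DKKST} S.~Donoso, A.~Koutsogiannis, B.~Kuca, W.~Sun and K.~Tsinas, \emph{Resolving the joint ergodicity problem for Hardy sequences}, preprint.
\bibitem{DKS} S.~Donoso, A.~Koutsogiannis and W.~Sun, \emph{Seminorms for multiple averages along polynomials and applications to joint ergodicity}, J. Anal. Math. 146 (2022), 1--64.
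\bibitem{Fr16} N.~Frantzikinakis, \emph{Some open problems on multiple ergodic averages}, arXiv:1103.3808.
\bibitem{Fr23} N.~Frantzikinakis, \emph{Joint ergodicity of sequences}, Adv. Math. 417 (2023), 108918.
\bibitem{FKr} N.~Frantzikinakis and B.~Kra, \emph{Convergence of multiple ergodic averages for some commuting transformations}, Ergodic Theory Dynam. Systems 25 (2005), 799--809.
\bibitem{FKu} N.~Frantzikinakis and B.~Kuca, \emph{Joint ergodicity for commuting transformations and applications to polynomial sequences}, Invent. Math. 239 (2025).
\bibitem{FKu2} N.~Frantzikinakis and B.~Kuca, \emph{Ergodic averages for sparse corners}, arXiv:2510.27627.
\bibitem{Fu} H.~Furstenberg, \emph{Ergodic behavior of diagonal measures and a theorem of Szemer\'edi on arithmetic progressions}, J. Analyse Math. 31 (1977), 204--256.
\bibitem{Ka} A.~A.~Karatsuba, \emph{Estimates of trigonometric sums by the method of I.~M.~Vinogradov, and their applications}, Trudy Mat. Inst. Steklov. 112 (1971), 241--255.
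\bibitem{KL} D.~Kerr and H.~Li, \emph{Ergodic Theory: Independence and Dichotomies}, Springer, 2016.
\bibitem{KS} B.~Kitchens and K.~Schmidt, \emph{Mixing sets and relative entropies for higher-dimensional Markov shifts}, Ergodic Theory Dynam. Systems 13 (1993), 705--735.
\bibitem{Kuca} B.~Kuca, \emph{Joint ergodicity -- 40 years on}, arXiv:2603.18974.
\bibitem{Led} F.~Ledrappier, \emph{Un champ markovien peut \^etre d'entropie nulle et m\'elangeant}, C. R. Acad. Sci. Paris 287 (1978), A561--A563.
\bibitem{Ma} G.~W.~Mackey, \emph{Borel structure in groups and their duals}, Trans. Amer. Math. Soc. 85 (1957), 134--165.
\bibitem{MR} J.~Moreira and F.~K.~Richter, \emph{A spectral refinement of the Bergelson--Host--Kra decomposition and new multiple ergodic theorems}, Ergodic Theory Dynam. Systems 39 (2019), 1042--1070.
\bibitem{OAI} OpenAI, \emph{Rokhlin's multiple-mixing problem for one transformation}, preprint (2026), github.com/openai/math.
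\bibitem{To} K.~Toyoda, \emph{On axioms of linear functions}, Proc. Imp. Acad. Tokyo 17 (1941), 221--227.
\bibitem{Zi} R.~J.~Zimmer, \emph{Ergodic actions with generalized discrete spectrum}, Illinois J. Math. 20 (1976), 555--588.
\end{thebibliography}
\end{document}
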